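# Past the crossroads: finite-time disappearance of black holes in quadratic gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In quadratic gravity a spin-2 ghost destabilizes the Schwarzschild black hole below a critical mass. The outcome has so far been studied through simulations and approximate arguments. We determine the possible outcomes analytically for the full nonlinear classical equations in spherical symmetry. The Wald entropy never increases along the event horizon. For a class of large data that includes all small perturbations of the critical black hole, only two directions remain. Either the solution approaches a static black hole along a sequence of times, or the horizon shrinks to zero radius in finite advanced time and a naked singularity forms. In the second case the limiting conformal geometry is Schwarzschild–de Sitter. We prove that this happens for arbitrarily small perturbations of every Schwarzschild black hole with $m_2M\le1/4$, and for an open set of finite perturbations at the critical mass itself.

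## 1. Introduction

A black hole that loses mass by Hawking radiation [1] eventually reaches curvatures at which corrections to General Relativity matter. A renormalizable model for them is Stelle's action [2]

$$
\mathcal S=\int d^4x\sqrt{-g}\,\left[\gamma R-\alpha\,C^{\mu\nu\rho\sigma}C_{\mu\nu\rho\sigma}+\beta R^2\right], \tag{1}
$$

which contains a spin-2 ghost of mass $m_2=\sqrt{\gamma/2\alpha}$. We set $m_2=1$ and measure masses as lengths. The Schwarzschild solution is linearly unstable below $M_c\simeq0.438$. At this mass it is crossed by a numerically constructed family of non-Schwarzschild black holes [3–5], one of which has now been certified by a computer-assisted proof [6].

Bonanno and Silveravalle [7] asked what an evaporating black hole does at this crossing. They argued against both the small Schwarzschild branch and the stable "Yukawa attractive" branch. They proposed that the black hole follows the unstable "Yukawa repulsive" branch to a static naked singularity, the massive triple point, and developed this picture with an ansatz for the energy flux [8]. The best information on the nonlinear classical dynamics is numerical [9, 10]. In particular, East and Siemonsen [9] found that, for one sign of the unstable mode, the horizon appears to reach zero size in finite time. We know of no proof of this behaviour, or of a classification of the outcomes.

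Here we give such a classification (Theorem 1) and prove that finite-time disappearance occurs (Theorem 2). The analysis is classical, so no Hawking flux is included.

Several tools are borrowed. The conformal form of the metric was used for static solutions in [11], and the corresponding time-dependent reduction of the action appears in [12]. Decreasing entropy was found for particular solutions of critical gravity in [13]. The double-null arguments follow Christodoulou and Dafermos [14]. The estimate of Sec. 3.2 adapts the Dray–'t Hooft–Redmount relation and mass inflation [15], and the barrier of Sec. 3.3 is modelled on the method of Payne and Sattinger [16].

## 2. Dynamical black holes in quadratic gravity

Solutions of the $\beta=0$ theory have $R=0$ and solve (1) for every $\beta$. We work in this sector and write

$$
ds^2=r^2\left(-2\Omega\,du\,dv+d\omega^2\right), \tag{2}
$$

where $d\omega^2$ is the unit sphere. Let $\hat R$ be the curvature of $-2\Omega\,du\,dv$. The reduced Lagrangian is proportional to $r^2(\hat R+2)+6(\nabla r)^2-\frac16(\hat R+2)^2$. With an auxiliary field $w$, equal to $(\hat R+2)/6$ on shell, it becomes $\Phi\hat R+6(\nabla r)^2+V$, where

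$$
\Phi=r^2-2w,\qquad V=2\Phi+6w^2=2r^2+6\left(w-\tfrac13\right)^2-\tfrac23 . \tag{3}
$$

The field equations, and the constraints they propagate, are

$$
r_{uv}=-\tfrac12\Omega\,wr,\qquad \Phi_{uv}=-\tfrac12\Omega V,\qquad(\ln\Omega)_{uv}=\Omega(3w-1), \tag{4}
$$

$$
(\Phi_u/\Omega)_u=6r_u^2/\Omega,\qquad(\Phi_v/\Omega)_v=6r_v^2/\Omega . \tag{5}
$$

The squared Weyl tensor is $12w^2/r^4$, and Schwarzschild has $w=2M/r$. The Wald entropy [17] of a sphere is $16\pi^2\gamma(\Phi+2)$, in agreement with [7].

"Affine" will always refer to the two-dimensional metric. By (5), $\Phi$ is convex in the affine parameter of every radial null ray. Put $N=-2\Phi_u\Phi_v/\Omega$. On a ray parametrized by $\Phi$, with $s=dr/d\Phi$, Eqs. (4) and (5) give

$$
N_\Phi=V+6Ns^2 . \tag{6}
$$

**Data of mass $M>0$.** On an outgoing ray $u=u_0$ lying in $\Phi>0$ we take Schwarzschild data, with $v\ge0$ the usual advanced time. On the ingoing ray $v=0$ we prescribe any smooth positive function $r(\Phi)$, $\Phi\in\mathbb R$, which is Schwarzschild for $u\le u_0$. The constraint fixes $\Omega$. Let $\Phi_A$ be the outermost zero of $N$ on $v=0$. We assume throughout that

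$$
\Phi_A<0 .
$$

Schwarzschild has $\Phi_A=4M^2-2$, so this includes all small perturbations with $M<1/\sqrt2$. By convexity, $\Phi_v>0$ wherever $\Phi>\Phi_A$.

System (4) is semilinear and regular at $r=0$. Picard iteration gives a maximal solution on a past set $\mathcal D$, which extends to any point in whose past $r$, $\Phi$ and $\ln\Omega$ are bounded. We continue this solution through zeros of $r$, and interpret them in Sec. 3.2. The letters $c,C$ denote positive constants.

### 2.1. A monotone mass

Define

$$
B=r^2+w=\Phi+3w,\qquad F=1-W=\frac{N}{4B^2},\qquad \chi=rw,\qquad a=\frac{\chi_\Phi}{B}=s-\frac r{2B},
$$

and a quasi-local mass by $4\mathcal M^2=W^2(\Phi+2W)$. Schwarzschild has $W=w$ and $\chi=2\mathcal M=2M$. From (6),

$$
F_\Phi=\frac{\Phi W+3w^2}{2B^2}+6Fa^2, \tag{7}
$$

$$
(4\mathcal M^2)_\Phi=-\frac{3W\Phi\,(w-W)^2}{B^2}-12W(\Phi+3W)Fa^2 . \tag{8}
$$

On ingoing rays put $\Lambda=-\Phi_u/(\Omega B^2)$. Then (5) and (7) give

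$$
\left(\ln\frac\Lambda W\right)_\Phi=6a^2+\frac1W\left(\frac{3w^2}{2B^2}+6Fa^2\right). \tag{9}
$$

Let $\mathcal I$ be the region $\{\Phi\ge0,\ \Phi_u<0\}$.

**Lemma 1.** *(a) In $\mathcal I$ one has $B>0$, $0<F<1$, $\mathcal M\ge M$, $\Phi_v\ge2MF$ and $N<16(\Phi+24)^2$.*

*(b) There is a constant $K$ such that $\Phi\ge-K$ wherever $\Phi_v\ge0$. If in addition $\Phi\le0$ and $\Phi_u<0$, then $N\le K$ and $|r|\le K$.*

*Proof.* (a) The ingoing ray through a point of $\mathcal I$ joins it to the Schwarzschild region within $\mathcal I$, so $N>0$ along it. By (7), $W$ grows inward. Hence $4B^2>N>0$, and $B$ cannot vanish. Equation (8) gives $\mathcal M\ge M$.

At $u_0$ we have $\Lambda/W=r^2/(MB)\le1/M$. By (9) this bound persists inward, so $\Phi_v=2F/\Lambda\ge2MF$.

Equation (7) also gives $\int w^2B^{-2}d\Phi<2/3$. Every interval of length 24 therefore contains a point with $|w|<B/6$, hence $B<2\Phi$. Since $N$ increases with $\Phi$, the bound on $N$ follows.

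(b) We have $N_\Phi\ge-2/3$ wherever $N\ge0$, and $V>0$ for $\Phi<-4/3$. So at points with $\Phi\le0$ and $\Phi_u<0$, $N$ is bounded above by its bound at $\Phi=0$ plus $8/9$.

Start at a point with $\Phi_v\ge0$ and $\Phi<-4/3$, and follow the ingoing ray outward. By (4), $\Phi_v$ stays positive until $\Phi=-4/3$. On the part where $\Phi$ rises, $N_\Phi\ge2\Phi+\frac32\Phi^2$. The bound on $N$ then bounds the starting value of $\Phi$ from below.

Finally, start at a point as in the last claim, with $|r|=r_1$ large. Move outward until $|r|=r_1/2$ or $\Phi=1$. On the way $N_\Phi\ge V\ge cr_1^4$ and $(\sqrt N)_\Phi\ge\sqrt{6V}\,|s|$. So $N\ge cr_1^4$ at the end, which bounds $r_1$. ∎

**Lemma 2.** *There is $\delta>0$ such that $|r|\ge\delta$ wherever $-\delta\le\Phi\le0$ and $\Phi_u<0$.*

*Proof.* Work on the ingoing ray through the point. On $0<\Phi\le1$, (6) gives $N\ge\Phi^2$ and $(\ln N)_\Phi\ge6s^2$. Thus $\int_\eta^1s^2d\Phi\le C\ln(2/\eta)$. Cauchy–Schwarz on dyadic intervals then yields

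$$
|r(\eta)-r(0)|\le C\sqrt{\eta\ln(2/\eta)} .
$$

Next, (7) gives $(\ln W)_\Phi\le-\Phi/2B^2$. Since $\mathcal M\ge M$ and $B\le\frac32r^2$, it follows that $\int_0^1\Phi\,r^{-4}d\Phi\le C$. Hardy's inequality reads $\int_\eta^1r^2\Phi^{-2}\le2r(\eta)^2/\eta+4\int_\eta^1s^2$. With Hölder's inequality,

$$
\ln\frac1\eta\le\left(\int_\eta^1\frac{\Phi}{r^4}\right)^{1/3}\left(\int_\eta^1\frac{r^2}{\Phi^2}\right)^{2/3}\le C\left(\frac{r(0)^2}{\eta}+\ln\frac2\eta\right)^{2/3}.
$$

Fixing a small $\eta$ gives $|r(0)|\ge c_0>0$.

Suppose that, moving inward, $|r|$ first falls to $c_0/2$ at $\Phi_1\in[-\delta,0]$. For small $\delta$ we have $V\ge c$ and $N\ge c(\Phi-\Phi_1)$ on $[\Phi_1,0]$. The same dyadic estimate gives $c_0/2\le C\sqrt{\delta\ln(2/\delta)}$, which is false for small $\delta$. ∎

### 2.2. The event horizon and its entropy

Let $u=u_*$ be the outermost outgoing ray on which $\Phi_v\le0$ throughout. It exists by Lemma 1(b), and it starts at $\Phi\le\Phi_A$. Let $0\le v<v_*\le\infty$ be its extent in $\mathcal D$.

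We need one stability estimate. Write (4) as $\psi_{uv}=\mathcal F(\psi)$, with $\psi=(r,\Phi,\ln\Omega)$. Suppose that

$$
\int_0^{v'}(1+|V|)\,\Omega\,dv<\infty\quad\text{on a ray }u=u', \tag{10}
$$

where $v'\le\infty$. As long as $\psi(u,v)$ is within distance 1 of $\psi(u',v)$, Eq. (3) bounds $|\mathcal F|$ by a multiple of this integrand. Integrating (4) and using continuity, we get

$$
|\psi(u,v)-\psi(u',v)|\le C(u'-u) \tag{11}
$$

for all $v<v'$ and all $u<u'$ close to $u'$.

**Proposition 3.** *Every outgoing ray with $u<u_*$ exists for all $v$, enters $\mathcal I$, and has $\Phi\to\infty$ and $r^2\to\infty$. The ray $u_*$, the event horizon, is affinely complete. On it $\Phi$ is non-increasing and tends to a limit $\Phi_\infty\in[-K,\Phi_A]$.*

*Proof.* Suppose a point with $u<u_*$ is not in $\mathcal D$, and choose it so that the rest of its past is. By convexity, $\Phi_v>0$ and $\Omega\le C\Phi_v$ on a small rectangle ending at this point. Then $\Phi_{uv}\le\Omega/3\le C\Phi_v$, so $\Phi_v$, $\Omega$ and $\Phi$ are bounded. Since $\Phi_v>0$, (4) also bounds $\int\Omega(V+\frac23)\,du$. By (3) this bounds $r_v$ and $(\ln\Omega)_v$. The solution therefore extends, a contradiction.

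A ray that enters $\mathcal I$ stays there, because $\Phi_{uv}\le0$. Along it $F$ increases and $\Phi_v\ge2MF$, so $\Phi\to\infty$. Also $r^2>\Phi/3$, since $B>0$. Moreover,

$$
(\ln|\Phi_u|)_\Phi=\frac VN\ge\frac{\Phi}{2B^2}=\frac{(1-3w/B)^2}{2\Phi}.
$$

As $\int w^2B^{-2}d\Phi<\infty$, we get $\Phi_u\to-\infty$, that is, $\int V\Omega\,dv=\infty$.

Suppose now that $u'<u_*$ is the first ray that misses the interior of $\mathcal I$. Eventually $\Phi_v/\Omega\ge c$ on it. There are two cases.

- If $\int V\Omega\,dv=\infty$, then eventually $\Phi_u<0$, so $\Phi\le0$ on the whole ray. Its affine length is then finite, and $V$ is bounded by Lemma 1(b). This is a contradiction.
- Otherwise the affine length is finite, since infinite length would give $V\ge2\Phi\to\infty$, and so (10) holds. By (11), nearby outer rays also have $\int V\Omega\,dv<\infty$. This contradicts the previous paragraph.

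The minimum of $\Phi$ on a ray $u<u_*$ occurs where $\Phi_v\ge0$. Hence $\Phi\ge-K$ on these rays, and by continuity on the horizon.

If the horizon had finite affine length, (5) would bound $r$ on it, and (11) would apply. For $v_*=\infty$, nearby outer rays would have $\Phi$ bounded, which is false. For $v_*<\infty$, $\psi$ would be bounded in the past of $(u_*,v_*)$, and the solution would extend. ∎

## 3. Black hole crossroads

**Theorem 1.** *For data of mass $M$ with $\Phi_A<0$, exactly one of the following holds.*

*(i) $v_*=\infty$. Along a sequence of times the exterior converges locally to a static, asymptotically flat black hole. Its mass is $M_f\ge M$, and its entropy is $16\pi^2\gamma(\Phi_\infty+2)$, no larger than the initial entropy $16\pi^2\gamma(\Phi_A+2)$.*

*(ii) $v_*<\infty$. The horizon radius tends to zero as $v\to v_*$, and $-2<\Phi_\infty<0$. The metric $r^{-2}ds^2$ converges locally to one conformal to Schwarzschild–de Sitter (Nariai if $\Phi_\infty=-4/3$). There is a naked singularity: the Weyl curvature is unbounded on a set of points, of bounded advanced time, from which light reaches infinity.*

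The proof occupies the rest of this introduction and Secs. 3.1 and 3.2. We first show that late-time limits are static.

Take as coordinates $U=u-u_*$ and the affine parameter $\lambda$ of the horizon, so that $\Omega=1$ on $U=0$. There $\Phi$ is convex, non-increasing and bounded. Hence $\lambda\Phi_\lambda\to0$ and, by (5), $\int\lambda r_\lambda^2\,d\lambda<\infty$. For any $\lambda_n\to\infty$ it follows that $r(0,\lambda_n\lambda)-r(0,\lambda_n)\to0$ locally uniformly in $\lambda>0$.

The boosted fields $\psi_n(U,\lambda)=\psi(U/\lambda_n,\lambda_n\lambda)$ obey

$$
\psi_n(U,\lambda)=\psi_n(0,\lambda)+\left[\psi_n(U,0)-\psi_n(0,0)\right]+\int_0^U\!\!\int_0^\lambda\mathcal F(\psi_n),
$$

and the bracket tends to zero in $C^1$. Suppose $r$ is bounded on the horizon and $r(0,\lambda_n)\to r_H$. By Gronwall's inequality and dominated convergence, $\psi_n$ converges for $\lambda>0$ to the solution with constant data $(r_H,\Phi_\infty,0)$. This holds on every rectangle where that solution is regular, and the first derivatives of $\Phi$ and $\ln\Omega$ converge as well.

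The limit is boost invariant, hence static with a non-degenerate horizon. Writing its two-metric as $-H\,dt^2+d\rho^2/H$, with the horizon at $\rho=0$, we have

$$
(Hr')'=wr,\qquad\Phi''=6r'^2,\qquad H''=2-6w,\qquad H'\Phi'+6Hr'^2=V. \tag{12}
$$

It inherits the bounds of Lemmas 1 and 2, apart from the one on $\Phi_v$.

The radius is indeed bounded on the horizon. Otherwise choose $\lambda_n$ at which $|r|$ attains record values $R_n\to\infty$, and repeat the argument with $r/R_n$, $\Phi/R_n^2$ and $R_n^2U$. The limit has constant data $(\pm1,0,0)$, and just outside its horizon $\Phi>0$, $\Phi_U<0$ and $\Phi_\lambda>0$. At the corresponding points of the original solution $N\ge cR_n^6$ and $B^2\le CR_n^4$. This contradicts $F<1$.

### 3.1. First direction: a static black hole

Suppose $r$ does not tend to zero on the horizon. Then some limit has $r_H\neq0$, and by the symmetry $r\to-r$ we take $r_H>0$.

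This limit reaches $\Phi>0$. Suppose instead that $\Phi\le0$ on the maximal interval $[0,\rho_1)$ where $H>0$. Then $(Hr')'\ge r_H^3/2$ and $H''\le2$.

- If $\rho_1=\infty$, then $r'\ge c/(1+\rho)$. So $r\to\infty$ and $(H\Phi')'=V\to\infty$.
- If $\rho_1<\infty$, bounded $r$ would force $H\le C(\rho_1-\rho)$ and hence $r'\ge c/(\rho_1-\rho)$. So again $r\to\infty$, and now $\Phi'\to\infty$ by (12).

In both cases there are points with $\Phi<0$, $\Phi'>0$ and $r>K$, against Lemma 1(b).

For $\Phi\ge0$, $N$ is increasing and locally bounded. By (6), $\int s^2d\Phi$ is locally finite, so $r$ is locally bounded. The equation $Ns_\Phi=wr-Vs$ then continues the solution to $\Phi=\infty$. This already gives $v_*=\infty$, because for finite $v_*$ convexity would bound $\Phi$ on $[u_0,u_*]\times[0,v_*)$.

We also have $r'>0$ everywhere. At a first zero of $r'$ we would have $w\le0$, after which $r$ would decrease, contradicting $3r^2>\Phi$. We may therefore use $z=\ln r$ as a coordinate. Define

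$$
f=\frac{Hr'^2}{r^2},\qquad k=\frac{H'r'}r,\qquad y=\frac{d\chi}{dr},\qquad D=B-y=\frac{\Phi_z}2,
$$

$$
q=w-1+f,\qquad A=k+2f-w,\qquad P=q+A .
$$

Equations (12) become

$$
w_z=y-w,\qquad f_z=w-A,\qquad q_z=y-A,\qquad fy_z=-DA=\Phi q+(2f-w)y, \tag{13}
$$

and imply

$$
fP_z=-2fP-kA,\qquad BP=ky+3wq . \tag{14}
$$

By (8), $\mathcal M$ decreases on $\Phi\ge0$ to a limit $M_f\ge M$.

**Lemma 4.** *On $\Phi\ge0$, $\chi$ is strictly increasing wherever $\chi<2M_f$, and strictly decreasing wherever $\chi>2\mathcal M$. In particular, $\chi$ is bounded.*

*Proof.* Put $J=fy/r'=4F\chi_\Phi/(\Lambda r^2)$. From (13) and $N=4fD^2$,

$$
J_\Phi=\frac{\Phi q}{r\Lambda B^2},\qquad q=w-W+\frac{f(B+D)}{B^2}\,y . \tag{15}
$$

Since $\chi=w\sqrt{\Phi+2w}$ and $2\mathcal M=W\sqrt{\Phi+2W}$, the differences $\chi-2\mathcal M$ and $w-W$ have the same sign. If either claim fails at a point, (15) shows that $J$ and $w-W$ share a sign from then on. It follows that $|\chi-2\mathcal M|\ge c$ from then on.

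By (7), $\int a^2d\Phi<\infty$. Also $s\le a+1/(2\sqrt\Phi)$ wherever $r^2\ge\Phi$. So for large $\Phi$, $r$ is comparable to $\sqrt\Phi$ and $B\le C\Phi$. Consequently $|w-W|\ge c/\sqrt\Phi$.

Furthermore, $W$ is comparable to $\Phi^{-1/2}$ and $\Lambda/W$ increases. Integrating (15) over $[\Phi/2,\Phi]$ therefore gives $|\chi_\Phi|\ge c$. Then $|w|\ge c\sqrt\Phi$, contradicting $\int w^2B^{-2}d\Phi<\infty$. ∎

Thus $w=O(1/r)$, $r^2/\Phi\to1$ and $F=1-2M_f/r+o(1/r)$. Equation (8) gives $\int\sqrt\Phi\,a^2d\Phi<\infty$, so $\Lambda/W$ has a finite positive limit by (9). In the radial coordinate $\sqrt\Phi$ the metric components are $r^2\Phi/(B^2F)$ and $r^2H=4r^2F/(B^2\Lambda^2)$. They tend to 1 and to a positive constant, respectively. The limit is asymptotically flat, and (i) holds.

### 3.2. Second direction: disappearance in finite time

Now suppose $r\to0$ on the horizon. Every boosted sequence then has the same limit, with $r\equiv0$, $\Phi$ linear in $\rho$, and

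$$
N=N_0(\Phi)-N_0(\Phi_\infty),\qquad N_0(\Phi)=\Phi^2+\tfrac12\Phi^3 .
$$

If $\Phi_\infty\le-2$, this solution comes arbitrarily close to $\Phi=0$ with $\Phi'>0$ and $r=0$, against Lemma 2. Hence $-2<\Phi_\infty<0$.

For $\Phi_\infty\ne-4/3$ we may rescale $\rho$ so that $H=w^2-w^3-N_0(\Phi_\infty)/4$. The limit of $r^{-2}ds^2$ is then $w^2$ times the Schwarzschild–de Sitter metric with areal radius $1/w$, mass $1/2$ and cosmological constant $\frac34N_0(\Phi_\infty)$. For $\Phi_\infty=-4/3$ it is the Nariai metric. In all cases $H$ has a second simple zero, where $\Phi=\Phi_c\in(-2,0)$.

To prove $v_*<\infty$, use the coordinates $\xi=-\ln(-U)$ and $\tau=\ln\lambda$, and let $\Omega$ now refer to them. The limit depends only on $\tau-\xi$. As $\tau-\xi\to\infty$ it has $\Omega\to0$ and $(\ln\Omega)_\xi=-(\ln\Omega)_\tau\to\kappa>0$.

Fix $0<\eta<\min(1,|\Phi_c|)$ and a much smaller $\epsilon$. Choose $L$ and then $\xi_0$ so that, on the half-line $\tau-\xi=L$, $\xi\ge\xi_0$,

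$$
|r|,\ |\Phi-\Phi_c|,\ |\Phi_\xi|,\ |\Phi_\tau|,\ \Omega\le\epsilon,\qquad(\ln\Omega)_\xi,\ -(\ln\Omega)_\tau\ge\tfrac34\kappa .
$$

We claim that $Z:=|r|+|\Phi-\Phi_c|<\eta$ for all $\xi\ge\xi_0$ and $\tau-\xi\ge L$.

If not, there is a point $Y$ with $Z(Y)=\eta$ such that $Z\le\eta$ on the triangle bounded by the half-line and the two null rays through $Y$. In this triangle $|\mathcal F|\le C\Omega$. A continuity argument in $\tau-\xi$ then gives

$$
(\ln\Omega)_\xi,\ -(\ln\Omega)_\tau\ge\tfrac12\kappa,\qquad\Omega\le\epsilon\,e^{-\kappa(\tau-\xi-L)/2}. \tag{16}
$$

Indeed, (16) makes the integral of $\Omega$ along any null segment $O(\epsilon)$, which improves the first two bounds.

For a point $X$ on the base, let $X_+=(\xi_X,\tau_Y)$ and $X_-=(\xi_Y,\tau_X)$ be the other corners of the null rectangle spanned by $X$ and $Y$. By (4) and (16),

$$
\psi(X)+\psi(Y)=\psi(X_+)+\psi(X_-)+O(\epsilon). \tag{17}
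$$

Slide $X$ along the base until $Z(X_+)=\eta/2$. By (17), the increments along each of the edges $X_\pm Y$ then satisfy $|\Delta r|+|\Delta\Phi|\ge\eta/3$.

The edge $X_\pm Y$ has affine length $l_\pm\le2\Omega(X_\pm)/\kappa$. The affine derivative of $\Phi$ in the direction of $Y$ starts at a value at least $-C\epsilon/\Omega(X_\pm)$. By (5) it increases to a final value $p_\pm$ with

$$
p_\pm l_\pm\ge6(\Delta r)^2-C\epsilon,\qquad p_\pm l_\pm\ge\Delta\Phi\ge-C\epsilon .
$$

Hence $p_\pm l_\pm\ge\eta^2/7$ for small $\epsilon$. At $Y$ we therefore have $\Phi<0$, $\Phi_u<0$ and $\Phi_v>0$. Using (17) for $\ln\Omega$,

$$
N(Y)=2\Omega(Y)\,p_+p_-\ge\frac{c\eta^4\,\Omega(Y)}{\Omega(X_+)\Omega(X_-)}\ge\frac{c\eta^4}{\epsilon}.
$$

For small $\epsilon$ this contradicts Lemma 1(b), and the claim follows.

An outgoing ray with $\xi\ge\xi_0$ thus keeps $\Phi<0$ as $v\to v_*$. By Proposition 3 it has $\Phi\to\infty$ as $v\to\infty$. Therefore $v_*<\infty$.

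It remains to see that the singularity is naked. On the horizon $w\to-\Phi_\infty/2>0$, so $12w^2/r^4\to\infty$. If $r$ has no zero in $u<u_*$, the neighbouring outer rays meet arbitrarily large curvature at $v<v_*$ and then reach infinity.

If $r$ does vanish in $u<u_*$, there is an outermost ray containing a zero. This is because every compact family of rays $u<u_*$ eventually lies in $\mathcal I$, where $r\neq0$. The ratio $w/r^2$ diverges at that zero: either $\Phi\ne0$ there, or $\Phi=0$ and $\Phi_v>0$. All outer rays reach infinity, so the four-dimensional spacetime already has a naked singularity at that point. This completes the proof of Theorem 1. ∎

### 3.3. Choosing the direction: ghost instability

Let bars denote the Schwarzschild solution of mass $M$ as a function of $\Phi$, with $\bar f=1-\bar w$. Let $\Phi_*$ be the value of $\Phi$ at which $\bar w=7/8$.

**Theorem 2.** *(a) Let $M\le1/4$. Suppose that $\Phi_A<4M^2-2$, and that $r<\bar r$ at $\Phi=\Phi_*$ on the initial ray. Then case (ii) occurs. These conditions are open, and they hold for arbitrarily small perturbations of Schwarzschild.*

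*(b) For $1/4\le M\le0.459$, a range that contains $M_c$, case (ii) occurs for a non-empty open set of data of mass $M$.*

Openness refers to the $C^1$ topology for $r(\Phi)$ on compact intervals. Steps 1–3 prove (a), and Step 4 proves (b).

**Step 1: small perturbations satisfy the hypotheses.** Prescribe $\chi=2M-\epsilon\varphi$, where $\varphi$ equals 1 up to a large radius and is then cut off. Clearly $r<\bar r$ at $\Phi_*$.

At $\Phi_A$ we have $W=1$, so $4\mathcal M^2=\Phi_A+2$. Integrate (8), using $w-W=-\epsilon\bar r\varphi/\bar B+O(\epsilon^2)$. This gives

$$
\Phi_A+2-4M^2=12M\epsilon^2\int_{2M}^\infty\left(\frac{\Phi\varphi^2}{\bar B^3}+\frac{\bar f}{\bar B^2}\left(\frac{d\varphi}{d\bar r}\right)^2\right)d\bar r+O(\epsilon^3).
$$

As the cutoff is moved to infinity, the coefficient of $\epsilon^2$ tends to $(8M^2-1)/(1+4M^2)^2$, which is negative.

**Step 2: the condition at $\Phi_*$ persists.** For $v<v_*$ an ingoing ray meets the horizon at $\Phi<4M^2-2$. By convexity it has $\Phi_u<0$ and $N>0$ down to and including $\Phi=4M^2-2$. We show that this forces $|r|\ne\bar r$ at $\Phi_*$. Continuity in $v$ then gives $|r|<\bar r$ there for all $v<v_*$.

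Put $x=-\Phi$, write $r$ for $|r|$, and set $d=r-\bar r$. For a function $\nu(x)$ define

$$
\Sigma(x,r)=\sqrt{\bar f}\,(x+3r^2+\nu d^2),\qquad E=\partial_x\Sigma^2+V-\tfrac16(\partial_r\Sigma)^2 .
$$

Along the ray, (6) gives

$$
\frac{d}{dx}(N-\Sigma^2)=-6r_x^2(N-\Sigma^2)-6\left(\Sigma r_x+\tfrac16\partial_r\Sigma\right)^2-E .
$$

So the inequality $N\le\Sigma^2$ propagates inward wherever $E\ge0$. Using $x=2\bar w-\bar r^2$, $\bar w_x=\bar w/2\bar B$ and $\bar r_x=-\bar r/2\bar B$, one finds

$$
\begin{aligned}
\frac{\bar BE}{d^2}={}&-\tfrac32x(r+\bar r)^2+(2\bar B\bar f\nu_x-\bar w\nu)(x+3r^2)+\nu\left(2\bar B\bar f\nu_x-\tfrac12\bar w\nu\right)d^2\\
&+\bar f\nu\left[6\bar r(r+\bar r)-2\bar B\right]+\bar f\nu^2\left(2\bar rd-\tfrac23\bar B\right).
\end{aligned} \tag{18}
$$

*From $\Phi=0$ to $\Phi_*$.* Here $\bar f\ge1/8$. Take $\nu=\mu x/\bar f$, where $\mu=(2+\frac23\ln\bar f)^{-1}\in[\frac12,1.63]$. Put $\sigma=(\frac23\mu+\frac12)\bar w/\bar f$. Then (18) equals $E_1+(\mu^2x/\bar f)E_2$, where

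$$
E_1=-\tfrac32x(r+\bar r)^2+6\mu\bar Br^2+6\mu x\bar r(r+\bar r)\ \ge\ 3\mu x\bar r^2,
$$

$$
E_2=2\bar wr^2+2x\bar rr-\tfrac83x\bar r^2+(2\bar B+\sigma x)d^2\ \ge\ x\bar r^2\left(\frac13-\frac4{2+\sigma}\right).
$$

Both bounds use $x\le2\bar w\le2\bar B$, and the second follows by minimizing over $d$. With $\zeta=\mu\bar w/\bar f$ we have $\sigma\ge0.96\,\zeta$. It therefore suffices that

$$
\left(3+\tfrac23\zeta\right)(2+0.96\,\zeta)-8\zeta\ge0,
$$

and this quadratic has negative discriminant. So $E\ge0$. At $\Phi=0$, the bound $\mathcal M\ge M$ is exactly $N\le\Sigma^2$. Hence $N\le\Sigma^2$ at $\Phi_*$.

*From $\Phi_*$ to $4M^2-2$.* Take $\nu=-2$. Then (18) equals

$$
\left(\bar w+\tfrac32\bar r^2\right)r^2-\bar r\,(2+2\bar f-3\bar r^2)\,r+4\bar w^2-7\bar w\bar r^2-20\bar f\bar r^2+\tfrac32\bar r^4+\tfrac43\bar f\bar B .
$$

Here $\frac78\le\bar w\le1$ and $\bar r\bar w\le\frac12$. The expression is therefore at least $\frac78r^2-\frac34r+\left(\frac{49}{16}-2-\frac{40}{49}\right)$, which is positive.

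If $r=\bar r$ at $\Phi_*$, the two choices of $\Sigma$ agree there, and $N\le\Sigma^2$ holds down to $\Phi=4M^2-2$. But $\Sigma=0$ at that point while $N>0$, a contradiction.

**Step 3: no static limit is available.** Suppose case (i) occurs. The limit has $\Phi_\infty<4M^2-2\le-7/4$ and, by Step 2, $\chi\le2M$ at $\Phi_*$. Since $V>0$ on its horizon, $D>0$ everywhere.

On the horizon $f=A=0$, $P=q=w_H-1$ and $y=\Phi_\infty q/w_H$. Equation (14) can be written as

$$
fP_z=\left(\frac{qB}y-2f-k\right)P-\frac{3wq^2}y .
$$

So $P$ and $y$ keep opposite signs as long as $y\ne0$ and $w>0$. There are three cases.

*Case $w_H=1$.* The limit is Schwarzschild with $4M_f^2=\Phi_\infty+2<4M^2$. This contradicts $M_f\ge M$.

*Case $w_H>1$.* Initially $y<0<P$. At a first zero of $y$ in $\Phi<0$, (14) gives $q\ge0$. If $q>0$, then $fy_z=\Phi q<0$, which is impossible for a zero reached from below. If $q=0$, the linear system (13) for $(q,y)$ gives $y\equiv0$, also impossible. So $\chi$ decreases strictly up to $\Phi=0$. By Lemma 4, $\chi(\Phi_*)>\chi(0)\ge2M_f\ge2M$, a contradiction.

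*Case $w_H<1$.* Initially $P<0<y$, and $w>0$ as long as $y>0$. Put

$$
Q=-q,\qquad G=2r^2-w,\qquad T=2fy-GQ .
$$

On the horizon $Q<1/8$, $r_H^2<1/4$ and $T>0$. While $y$, $Q$ and $T$ are positive, $P<0$ means $A<Q$, and (13) gives

$$
DA=wy-BQ-T . \tag{19}
$$

This has three consequences.

- We have $fy_z\ge-wy$, so $y$ does not vanish.
- We have $Q_z=A-y<0$. This is immediate if $y\ge Q$, and (19) gives $A<0$ if $y<Q$. Hence $Q<1/8$.
- We have $f_z>w-Q\ge\frac34-f$, so $f\ge\frac34(1-r_H/r)$.

Suppose $T$ has a first zero at which $Q>0$. There $G=2fy/Q>0$. If $f\le Q$, then $w\ge3/4$ and $r^2>3/8$. This gives $f>\frac34(1-\sqrt{2/3})>\frac18$, a contradiction. So $f>Q$ and $2y<G$.

At this zero, $A<Q$ reads $y(w+Q)<2BQ$. Then (13) and (19) give

$$
DT_z=y\left[Gr^2+Q(5r^2+2w)-y(2r^2+w+Q)\right]>r^2y\,(G+3Q-2y)>0 .
$$

This is impossible at a first zero.

Two possibilities remain. If $Q>0$ forever, then $y_z\ge-wy/f$ with $w=O(1/r)$, so $y$ stays above a positive constant. If $Q$ reaches zero, then $q_z=y-P+q$ keeps $q>0$ afterwards, so $A<0$ and $y$ increases. Either way $\chi=\int y\,dr$ is unbounded, against Lemma 4.

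Case (i) is excluded, and (a) follows from Theorem 1.

**Step 4: masses up to and beyond the crossing.** The Schwarzschild solution crosses $\Phi=0$ at $r^2=b:=(4M)^{2/3}\in[1,\frac32]$. Continue the initial data inward from there by $r^2=j:=b+2\Phi$. Then

$$
V=j-b+\tfrac38(j+b)^2,\qquad\frac{d}{dj}\frac N{j^3}=\frac V{2j^3},\qquad\left.\frac N{j^3}\right|_{j=b}=\frac9b-\frac92\ge\frac32 .
$$

For $j\ge0.29$, convexity in $b$ shows that $V$ is largest at $b=3/2$, where it equals $V_1=\frac38j^2+\frac{17}8j-\frac{21}{32}$. This polynomial is negative at $j=0.29$ and vanishes at $j_0=0.2936\ldots$. Direct integration gives

$$
\int_{j_0}^{3/2}\frac{V_1}{j^3}\,dj=2.77\ldots<3 .
$$

So $N>0$ down to $j=0.29$, where $V<0$. Both facts survive smoothing the corner at $\Phi=0$.

On the next $\Phi$-interval, of length $e^{-2n}$, insert a small oscillation of $r$ with $6\int s^2d\Phi=n$, and then continue the data arbitrarily. Since $V<0$ on this interval, $N$ stays positive across it. The affine derivative of $\Phi$ drops by a factor $e^{-n}$, while the added affine length tends to zero as $n\to\infty$.

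Use the affine parameter as $u$. Up to the inner end of the oscillation, the data for $\psi$ are bounded uniformly in $n$. The solution therefore exists, with uniform bounds, for a short time independent of $n$. On the outgoing ray through the inner end, $\Phi_u=O(e^{-n})$ initially and $\Phi_{uv}=-\frac12\Omega V\ge c$.

For large $n$ this produces a point with $\Phi_u>0$ and $\Phi>\Phi_A$, and the existence of such a point is an open condition. By convexity, the ingoing ray through it never meets the horizon, where $\Phi\le\Phi_A$. Hence $v_*<\infty$, which is case (ii). ∎

## 4. Conclusions

In spherical symmetry, the classical evolution of a small black hole in quadratic gravity has two possible directions. It can approach a static black hole with no less mass and no more entropy, or it can disappear in finite advanced time in a naked singularity. For $M\le1/4$ we have proved that arbitrarily small perturbations lead to the second outcome. This establishes the finite-time behaviour seen in [9], and identifies the limiting conformal geometry.

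The result also constrains the scenario of [7, 8]. According to the numerical solutions described there, Yukawa repulsive black holes are heavier than $M_c$. By the first law they therefore have more entropy than the crossing solution. Theorem 1 shows that data whose entropy does not exceed the crossing value cannot settle on any of them. Moreover, the horizon radius cannot tend to zero by a slow drift towards the massive triple point: whenever it tends to zero, it does so at finite advanced time. Following the repulsive branch would require a quantum flux that reverses the classical entropy law.

Some questions remain open. For $1/4<M\le M_c$ we have proved the dichotomy and the occurrence of disappearance, but not which direction arbitrarily small perturbations select. Convergence in case (i) is established only along a sequence of times. We have not treated non-spherical perturbations, the retarded time at which the singularity is seen from infinity, or the spacetime to its future.
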